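\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\m}{\mathtt m}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\Arm}{\mathsf{Arm}}
\newcommand{\Wall}{\mathsf{Wall}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\not\leftrightarrow}

\begin{document}
\title{Sharp correlation length of the two-dimensional random field Ising model via affine curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Ising model in an i.i.d.\ centered Gaussian field of variance $\epsilon^2$, at any temperature below the critical temperature of the pure model, including zero. We prove that the correlation length is $\exp((c_\beta+o(1))\epsilon^{-4/3})$ as $\epsilon\to0$. Up to a universal factor, $c_\beta$ is the time that the affine curvature flow takes to contract the normalized Wulff shape to a point. We also prove that the boundary influence then decays exponentially, on a length with the same asymptotics.
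\end{abstract}

\section{Introduction}

Let $h=(h_v)_{v\in\Z^2}$ be independent standard Gaussian variables, with law $\P$ and expectation $\E$. On a finite set $\Omega\subset\Z^2$, the random field Ising model (RFIM) has Hamiltonian
\[
H^\pm_\Omega(\sigma)=-\sum_{u\sim v,\ \{u,v\}\cap\Omega\neq\emptyset}\sigma_u\sigma_v-\epsilon\sum_{v\in\Omega}h_v\sigma_v ,
\]
where $\sigma\equiv\pm1$ outside $\Omega$ and each edge is counted once. We write $\mu^\pm_\Omega$, $\langle\cdot\rangle^\pm_\Omega$ and $Z^\pm_\Omega$ for the Gibbs measure, its expectation and the partition function at inverse temperature $\beta$. For $\beta=\infty$ the measure sits on the ground state. Let $\Lambda_r(x)=\{v\in\Z^2:|v-x|_\infty\le r\}$ and $\Lambda_r=\Lambda_r(o)$, where $o$ is the origin. The boundary influence
\[
\m(N)=\tfrac12\,\E\big[\langle\sigma_o\rangle^+_{\Lambda_N}-\langle\sigma_o\rangle^-_{\Lambda_N}\big]
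\]
is non-increasing in $N$, and it defines two correlation lengths:
\[
\psi(\beta,a,\epsilon)=\min\{N:\m(N)\le a\},\qquad
\xi(\beta,\epsilon)=\min\{L:\m(N)\le e^{-N/L}\text{ for all }N\ge L\}.
\]
The first is the length studied by Ding and Wirth \cite{DW}. The second controls the exponential decay.

Three ingredients enter the asymptotics of these lengths. The first comes from the pure model at $\beta>\beta_c$. Let $m^*$ be its spontaneous magnetization. Let $\tau(x)=-\lim_j(\beta j)^{-1}\log\langle\sigma_o\sigma_{[jx]}\rangle_{\beta^*}$ be its surface tension, where $\beta^*$ is dual to $\beta$. For $\beta=\infty$ we put $m^*=1$ and $\tau(x)=2|x|_1$. The normalized Wulff shape $K_\beta$ is the convex body with support function $\tau/(2m^*)$. Thus $K_\infty=[-1,1]^2$.

The second is the affine curvature flow. In terms of the support function $\varphi_t(\theta)$ of a convex body, it reads
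\begin{equation}\label{eq:flow}
\partial_t\varphi_t=-\tfrac34(\varphi_t+\partial_\theta^2\varphi_t)^{-1/3}.
\end{equation}
A smooth body $K$ with positive curvature keeps these properties under the flow and contracts to a point at a finite time $T(K)$ \cite{ST,And}. The unit disc has $T=1$. Since $T$ is increasing and $T(\lambda K)=\lambda^{4/3}T(K)$, it extends by continuity to all convex bodies.

The third is a universal constant. For a closed polygon $\gamma$, possibly self-intersecting, let $|\gamma|$ be its length and $W(\gamma)$ the integral of its winding number against planar white noise. Let $\mathcal I_L$ be the maximum of $W(\gamma)/|\gamma|$ over those $\gamma$ that lie in the disc of radius $L$ and have all sides of length at least $1$. Cheng, Otto and Palmieri \cite[Theorem 1]{COP} proved that the following limit exists:
\begin{equation}\label{eq:COP}
\iota=\lim_{L\to\infty}\E\,\mathcal I_L/(\log L)^{3/4}\in(0,\infty).
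\end{equation}
Throughout the paper we write
\[
n(t)=\exp\big(t(\iota\epsilon)^{-4/3}\big).
\]

\begin{theorem}\label{thm:main}
Let $\beta\in(\beta_c,\infty]$.
\begin{enumerate}
\item[(i)] If $0<t<T(K_\beta)$, then $\m(n(t))\to m^*$ as $\epsilon\to0$.
\item[(ii)] If $t>T(K_\beta)$ and $\epsilon$ is small enough, then $\m(N)\le e^{-N/n(t)}$ for all $N\ge n(t)$.
\end{enumerate}
Consequently, for every $a\in(0,m^*)$,
\[
\lim_{\epsilon\to0}\epsilon^{4/3}\log\psi(\beta,a,\epsilon)=\lim_{\epsilon\to0}\epsilon^{4/3}\log\xi(\beta,\epsilon)=\iota^{-4/3}\,T(K_\beta).
\]
\end{theorem}

\begin{remark}
The order $\log\psi=\Theta(\epsilon^{-4/3})$ was found in \cite{DW}, with the lower bound at $\beta=\infty$. The lower bound was extended to large $\beta$ by Ding and Zhuang \cite{DZ}, and to all $\beta>\beta_c$ by Ding, Huang and Xia \cite{DHX}. These results leave the constant undetermined. For $\beta\le\beta_c$ the lengths are of a different order \cite{DSS,DHX}.
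\end{remark}

\begin{remark}
Whether the rate of exponential decay also obeys the $\epsilon^{-4/3}$ law was asked in \cite[Remark 1.5]{DW}; see also \cite[Section 7]{AHP}. The best previous bound on the inverse rate that we know of is $\exp(e^{C\epsilon^{-2}})$, due to Bar-Nir \cite{BN}. Part (ii) lowers it to $n(T(K_\beta)+o(1))$, and part (i) shows that no smaller constant gives a bound of the form (ii). We do not prove a matching lower bound on the purely asymptotic length $\limsup_N N/\log(1/\m(N))$.
\end{remark}

The prediction that a weak random field destroys order in two dimensions goes back to Imry and Ma \cite{IM}, and it was proved by Aizenman and Wehr \cite{AW}. Rates of decay followed in \cite{Cha,AP}. Exponential decay was established by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}. The exponent $4/3$ is tied in \cite{DW} to the greedy lattice animal normalized by its boundary, and through it to the matching theorem of Leighton and Shor \cite{LS}. The associated continuum problem has been studied in \cite{RW,OPW,OP,COP}, culminating in \eqref{eq:COP}.

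The limit \eqref{eq:COP} concerns the Euclidean perimeter, whose isotropy is preserved from scale to scale. The surface tension of a lattice model is anisotropic, and we show that its shape changes with the scale according to \eqref{eq:flow}. We identify the flow from its symmetries, in the spirit of Alvarez, Guichard, Lions and Morel \cite{AGLM}.

The difficulty in part (ii) is different. The proofs in \cite{DX,AHP} need paths of disagreement to be obstructed at many scales, and they obtain an obstruction only with probability $e^{-C\epsilon^{-2}}$. We show that beyond the correlation length this probability is bounded below uniformly in $\epsilon$, at enough scales to run their argument.

\section{Overview of the proof}

We first fix notation. We then state the four propositions that make up the proof, and finally collect the correlation inequalities that we use.

\subsection{Notation}

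Constants $c,C>0$ may depend on $\beta$ and on fixed parameters such as $t$ and $\eta$, but not on $\epsilon$, which is always small. We write $T=T(K_\beta)$, $h(A)=\sum_{v\in A}h_v$, and $\partial A$ for the edge boundary of $A$. Paths of spins are nearest-neighbor paths.

We always work at finite $\beta$. In the \emph{zero temperature case} of Theorem~\ref{thm:main}, we let $\beta=\beta(\epsilon)\ge\epsilon^{-2}$ be any value so large that $\m(N)$ is within $\exp(-\epsilon^{-2})$ of its zero temperature value for all $N\le\exp(\epsilon^{-2})$. In this case $m^*$, $\tau$ and $T$ keep their values at infinity. Nothing will depend on the choice of $\beta(\epsilon)$, so we may let $\beta\to\infty$ at the end.

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-\exp(-c\epsilon^{-3/2})$. Except in the last step of the paper, we stay in a box of side $\exp(C\epsilon^{-4/3})$. Union bounds over tuples of points of bounded size in this box preserve overwhelming probability.

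We realize $h_v$ as the white noise of the unit square centered at $v$. As in \cite[Section 5]{DW}, for a polygonal path $\gamma$ we let $w_\gamma$ be the winding number of $\gamma$ closed by a segment, and $W(\gamma)$ its integral against the noise. This is a sum over signed triangles, and we take a version that is continuous in the vertices. If $\gamma$ is cut into pieces $\gamma_i$ and $\Gamma$ is the polygon through the cutting points, then
\begin{equation}\label{eq:add}
W(\gamma)=W(\Gamma)+\sum_iW(\gamma_i).
\end{equation}
The Sobolev inequality for $w_\gamma$ gives $\operatorname{Var}W(\gamma)\le C|\gamma|^2$. By Dudley's bound, the supremum of $|W|$ over triangles in a square of side $r$ has mean $O(r)$. Hence by Gaussian concentration, w.o.p.\ all triangles $\Delta$ and sites $v$ in our box satisfy
\begin{equation}\label{eq:tri}
\epsilon|W(\Delta)|\le\epsilon^{1/4}(1+\operatorname{diam}\Delta),\qquad\epsilon|h_v|\le\epsilon^{1/4}.
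\end{equation}
For a function $\varphi$ on $\mathbb R^2$ and $\gamma=(x_0,\dots,x_k)$, we put $\varphi(\gamma)=\sum_i\varphi(x_{i}-x_{i-1})$.

\subsection{Emergence of the affine curvature flow}

Heuristically, a droplet with boundary $\gamma$ costs $\tau(\gamma)-2m^*\epsilon W(\gamma)$. Optimizing over the small scales replaces $\tau$ by a smaller effective surface tension. This operation is monotone, and it commutes with area-preserving linear maps because they preserve white noise. Also, Gaussian fluctuations are of relative size $\epsilon\sqrt{\log n(t)}=O(\epsilon^{1/3})$ uniformly in space, so the operation is deterministic in the limit. These properties single out \eqref{eq:flow}. In Section~\ref{sec:poly} we make this precise and obtain the following.

\begin{proposition}\label{prop:poly}
Let $K=-K$ be a convex body with support function $\varphi$, and let $n=n(t)$. Consider closed polygons $\gamma\subset[-n,n]^2$ whose sides have length at most $1$, and let $k$ denote the number of sides.
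\begin{enumerate}
\item[(i)] If $t<T(K)$ and $\eta>0$, then w.o.p.\ every such $\gamma$ satisfies $\epsilon|W(\gamma)|\le\varphi(\gamma)+\eta k$.
\item[(ii)] If $t>T(K)$, there is $\eta>0$ such that, with probability at least $1/2$, some simple such $\gamma$ satisfies $\epsilon W(\gamma)\ge\varphi(\gamma)+\eta k$.
\end{enumerate}
\end{proposition}

\subsection{Lower bound on correlation length}

Let $\Arm^\pm(x,r)$ be the event that a path of $\pm$ spins joins $\Lambda_r(x)$ to $\Lambda_{2r}(x)^c$. Let $\Wall^\pm(x,r)$ be the complement of $\Arm^\mp(x,r)$. Put $b=\lceil\epsilon^{-1/20}\rceil$. In Section~\ref{sec:lower} we transfer Proposition~\ref{prop:poly} to the RFIM. Large droplets are absent before time $T$, and some appear after it.

\begin{proposition}\label{prop:drop}
\begin{enumerate}
\item[(i)] If $t<T$, then $\m(n(t))\to m^*$. Moreover, w.o.p.\ $\mu^\pm_\Omega(\Arm^\mp(x,r))\le e^{-c\beta r}$ for all $\Omega\subset\Lambda_{n(t)}$, all $x$ and all $r\ge10b$.
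\item[(ii)] If $0<t_0<T<t$, then $\m(n(t_0))-\m(n(t))\ge n(t)^{-10}$.
\end{enumerate}
\end{proposition}

\subsection{Upper bound on correlation length}

The droplets given by part (ii) may be extremely rare. In Section~\ref{sec:upper} we show that, after a negligible number of further scales, the field screens a whole box from its surroundings with probability bounded below.

\begin{proposition}\label{prop:freeze}
There are constants $c_1,C_1$ and an integer $\ell=n(T+o(1))$ such that the increasing event
\[
E=\big\{h:\ \mu^-_{\Lambda_{C_1\ell}}(\Wall^+(o,\ell))\ge1-\ell^{-1/3}\big\}
\]
has probability at least $c_1$.
\end{proposition}

The translates of $E$ and $-E$ act as a random field of order one at scale $\ell$. In Section~\ref{sec:decay} we use this field in place of $h$.

\begin{proposition}\label{prop:decay}
For every $\eta>0$ and small $\epsilon$, we have $\m(N)\le\exp(-N/\ell^{1+\eta})$ for all $N\ge\ell^{1+\eta}$.
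\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is in Proposition~\ref{prop:drop}. Part (ii) follows from Proposition~\ref{prop:decay} with $\eta$ so small that $\ell^{1+\eta}\le n(t)$. Together they give the limit for $\psi$ and the upper bound for $\xi$. If $\xi\le n(t)$ with $t<t'<T$, then $\m(n(t'))$ is $o(1)$, which contradicts (i).
\end{proof}

\subsection{Monotonicity and two replicas}

We use the FKG inequality and stochastic monotonicity in the field and the boundary condition without comment. In particular, $\mu^+_\Omega$ decreases and $\mu^-_\Omega$ increases with $\Omega$. All statements have a mirror image under $(h,\sigma)\mapsto(-h,-\sigma)$.

\begin{lemma}\label{lem:screen}
Let the boxes $\Lambda_{2r}(x_i)$ be disjoint and non-adjacent, and let $f_i\ge0$ be increasing functions of the spins in $\Lambda_r(x_i)$. Let $\mu=\mu^+_\Omega$, or let $\mu=\mu^-_\Omega$ with $\Omega$ containing the boxes. Then
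\[
\mu\Big(\prod_if_i\Big)\ge\mu\Big(\bigcap_i\Wall^+(x_i,r)\Big)\prod_i\mu^+_{\Omega\cap\Lambda_{2r}(x_i)}(f_i).
\]
In particular, $\langle\sigma_v\rangle^+_{\Omega\cap\Lambda_{2r}(v)}-\langle\sigma_v\rangle^+_\Omega\le2\mu^+_\Omega(\Arm^-(v,r))$.
\end{lemma}
\begin{proof}
Reveal the spins outside the boxes and explore the minus clusters that enter from there. On the wall events these clusters avoid every $\Lambda_r(x_i)$. The unexplored spins then follow independent plus measures on subsets of the boxes.
\end{proof}

Let $G_\Omega=\beta^{-1}\log(Z^+_\Omega/Z^-_\Omega)$. It is odd in $h$, and
$\partial G_\Omega/\partial h_v=\epsilon(\langle\sigma_v\rangle^+_\Omega-\langle\sigma_v\rangle^-_\Omega)\in[0,2\epsilon]$.
Let $I$ be finite and $O$ cofinite, disjoint and non-adjacent. Let $F^{+-}=-\beta^{-1}\log Z^{+-}$ be the free energy on $U=(I\cup O)^c$ with plus spins on $I$ and minus spins on $O$, and define $F^{-+},F^{++},F^{--}$ likewise. As in \cite{AP,AHP}, put
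\[
\T(I,O)=F^{+-}+F^{-+}-F^{++}-F^{--},
\]
an even function of the field in $U$. With $\Omega=O^c$, sending the field on $I$ to $\pm\infty$ shows that
\begin{equation}\label{eq:osc}
G^-:=F^{--}-F^{-+}\le G_\Omega\le F^{+-}-F^{++}=:G^+,\qquad G^+-G^-=\T(I,O).
\end{equation}
Both $G^+$ and $G^-$ are increasing in $h$.

We use the representation of Chayes, Machta and Redner \cite{CMR}. Given $h$, sample $\sigma\sim\mu^+_U$ and $\sigma'\sim\mu^-_U$ independently. Toss an independent coin of success probability $1-e^{-4\beta}$ for each edge meeting $U$. An edge is \emph{open} if its coin succeeds and $(\sigma,\sigma')=(+,-)$ at both ends. Let $\PP_U$ be the resulting law, and let $\lr$ denote connection by open edges.

\begin{lemma}\label{lem:rep}
\begin{enumerate}
\item[(a)] $\PP_U(v\lr U^c)=\frac12(\langle\sigma_v\rangle^+_U-\langle\sigma_v\rangle^-_U)$ and $\PP_U(I\nlr O)=e^{-\beta\T(I,O)}$.
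\item[(b)] $\PP_U$ is positively associated. If $V_i\subset U$ are disjoint and non-adjacent, and $D_i$ is an increasing event of the edges meeting $V_i$, then $\PP_U(\bigcap D_i)\le\prod\PP_{V_i}(D_i)$. In particular $\T$ increases with $I$ and $O$.
\item[(c)] $\E\T(\Lambda_r,\Lambda_R^c)\ge\epsilon r\,\m(R+r)$ for $R\ge2r\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $\sigma+\sigma'$, the spins $(\sigma-\sigma')/2$ form a zero-field Ising model at inverse temperature $2\beta$ on $\{\sigma\ne\sigma'\}$. The open edges are its Edwards--Sokal bonds between plus spins. Passing from $Z^{++}Z^{--}$ to $Z^{+-}Z^{-+}$ reverses its boundary condition on $O$. This gives (a). Part (b) holds because the open edges are increasing functions of $\sigma$, $-\sigma'$ and the coins.

Part (c) is the argument of \cite{AW}. Let $g=h(\Lambda_r)/|\Lambda_r|^{1/2}$. Gaussian integration by parts gives $\E[gG_{\Lambda_R}]\ge2\epsilon|\Lambda_r|^{1/2}\m(R+r)$. By \eqref{eq:osc} the left side is at most $\E\T(\Lambda_r,\Lambda_R^c)$, since $G^\pm$ are independent of $g$.
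\end{proof}

\section{Polygons in white noise}\label{sec:poly}

This section proves Proposition~\ref{prop:poly}. Here limits, and the words ``for small $\epsilon$'', refer to an arbitrary ultrafilter converging to $0$. This loses nothing. If the proposition failed, a diagonal argument would give one sequence $\epsilon_j\to0$ along which it fails for every choice of the constants, and we would take an ultrafilter carried by that sequence.

\subsection{The effective surface tension}

Let $\mathcal P(N)$ be the set of polygonal paths with at most $N$ sides and length at most $N$. For the support function $\varphi$ of any compact convex set, let $\A_\varphi(\gamma)=\varphi(\gamma)-\epsilon W(\gamma)$. With $n=n(t)$ and $M>|z|$, define
\[
X_M(z)=\tfrac1n\min\{\A_\varphi(\gamma):\gamma\in\mathcal P(Mn)\text{ goes from $0$ to $nz$}\},\qquad
S_t\varphi(z)=\inf_M\lim_{\epsilon\to0}\E X_M(z).
\]
The value $-\infty$ is allowed. By the variance bound and Gaussian concentration, $|X_M(z)-\E X_M(z)|\le\delta$ w.o.p.\ for each $\delta>0$. So bounds on $X_M$ in probability and in mean are equivalent.

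\begin{lemma}\label{lem:S}
The map $\varphi\mapsto S_t\varphi(z)$ is increasing and concave, and it commutes with adding a linear function. For $\lambda>0$ and $B\in SL_2(\mathbb R)$,
\[
S_t\varphi(\lambda z)=\lambda S_t\varphi(z),\qquad S_t(\varphi\circ B)=(S_t\varphi)\circ B,\qquad S_t\varphi(0)\le S_t\varphi(z)+S_t\varphi(-z).
\]
\end{lemma}
\begin{proof}
The first claims hold for $X_M$, which is a minimum of affine functions of $\varphi$. The processes $W(\lambda\gamma)/\lambda$ and $W(B\gamma)$ have the law of $W(\gamma)$, and these maps only change $M$ by a bounded factor. For the last inequality, concatenate two paths.
\end{proof}

\begin{lemma}\label{lem:unif}
Let $\varphi,\varphi'$ be support functions, $\eta>0$ and $n=n(t)$.
\begin{enumerate}
\item[(a)] If $S_t\varphi\ge\varphi'$, then w.o.p.\ every $\gamma\in\mathcal P(n)$, with endpoints $x$ and $y$ say, satisfies $\A_\varphi(\gamma)\ge\varphi'(y-x)-\eta n$.
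\item[(b)] If $S_t\varphi\le\varphi'$, there is $M'$ such that w.o.p.\ all $x,y$ with $|x-y|\le n$ are joined by some $\gamma\in\mathcal P(M'n)$ with $\A_\varphi(\gamma)\le\varphi'(y-x)+\eta n$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $x,y\in\delta n\Z^2$ with $|x-y|\le2n$. Then $(y-x)/n$ takes finitely many values. So both claims hold with error $2\delta n$, and with $\mathcal P(3n)$ in (a), by the definition of $S_t$, concentration and a union bound. For general $x,y$, add segments to the nearest grid points. This changes the terms involving $\varphi$ and $\varphi'$ by $O(\delta n)$. It changes $\epsilon W$ by the contribution of two triangles, which is $o(n)$ by \eqref{eq:tri}.
\end{proof}

\begin{lemma}\label{lem:semi}
If $S_t\varphi\ge\varphi'$, then $S_{t+s}\varphi\ge S_s\varphi'$. If $S_t\varphi\le\varphi'$, then $S_{t+s}\varphi\le S_s\varphi'$.
\end{lemma}
\begin{proof}
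Let $n=n(t)$ and $n'=n(s)$. Cut any $\gamma\in\mathcal P(Mnn')$ into at most $4Mn'$ pieces in $\mathcal P(n)$. Let $\Gamma$ be the polygon through the cutting points, so that $\Gamma/n\in\mathcal P(4Mn')$. In the first case, \eqref{eq:add} and Lemma~\ref{lem:unif}(a) give $\A_\varphi(\gamma)\ge\A_{\varphi'}(\Gamma)-4\eta Mnn'$. Minimize, use the scaling of $W$, and let $\eta\to0$.

In the second case take any $\Gamma$ with $\Gamma/n\in\mathcal P(Mn')$. Subdivide it into at most $2Mn'$ sides of length at most $n$, and replace each by the path of Lemma~\ref{lem:unif}(b). The result is some $\gamma\in\mathcal P(2MM'nn')$ with $\A_\varphi(\gamma)\le\A_{\varphi'}(\Gamma)+2\eta Mnn'$. Minimize, let $\eta\to0$, and then let $M\to\infty$.
\end{proof}

\subsection{Discs and ellipses}

\begin{lemma}\label{lem:disc}
Let $\varphi=r|\cdot|$ with $r\ge0$. If $t<r^{4/3}$, then $S_t\varphi=(r^{4/3}-t)^{3/4}|\cdot|$. If $t>r^{4/3}$, then $S_t\varphi(0)<0$.
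\end{lemma}
\begin{proof}
Let $n=n(t)$. By \eqref{eq:COP} and concentration, $\epsilon\mathcal I_{Cn}\to t^{3/4}$ in probability for each $C>0$.

Suppose $t>r^{4/3}$. With probability tending to one, some closed $\gamma$ in the disc of radius $n$ has sides of length at least $1$ and $\A_\varphi(\gamma)\le-\eta|\gamma|$, where $\eta=(t^{3/4}-r)/2$. Traversing it repeatedly, we may assume $|\gamma|\ge Mn$. Cut it into arcs of equal length in $[Mn,2Mn]$, and join both ends of each arc to the origin. The added segments cancel in the sum of the values of $W$. So one of the resulting loops has $\A_\varphi\le-(\eta M-2r)n$, and it lies in $\mathcal P((2M+3)n)$. For large $M$ this gives $S_t\varphi(0)<0$.

Suppose $t<r^{4/3}$. Subdivide a closed $\gamma\in\mathcal P(Mn)$ into sides of length at most $1$, and round its vertices to $\delta\Z^2$. By \eqref{eq:tri} this changes $\A_\varphi$ by at most $C\delta Mn$. The new polygon has sides of length at least $\delta$. By scaling and \eqref{eq:COP}, with probability tending to one all such polygons have $\A_\varphi\ge0$. Hence $S_t\varphi(0)=0$.

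By Lemma~\ref{lem:S} it follows that $S_t\varphi=r'|\cdot|$ for some $r'\in[0,r]$. By Lemma~\ref{lem:semi}, $S_{t+s}\varphi(0)=S_s(r'|\cdot|)(0)$. As $s$ grows, the left side turns negative at $s=r^{4/3}-t$ and the right side at $s=(r')^{4/3}$. These two values therefore agree.
\end{proof}

By Lemma~\ref{lem:S}, $S_s$ thus contracts an ellipse of area $\pi r^2$ about its center by the factor $(1-sr^{-4/3})^{3/4}$. We need the ellipses with support functions
\[
e_{\lambda,\varrho}(z)=\sqrt{\varrho\lambda z_1^2+\lambda^2z_2^2}-\lambda z_2\qquad(\lambda,\varrho>0).
\]
They pass through the origin with outer normal $u=(0,1)$ and radius of curvature $\varrho$. Their semi-axes are $\sqrt{\varrho\lambda}$ and $\lambda$, so
\begin{equation}\label{eq:ell}
S_se_{\lambda,\varrho}(u)=-\tfrac34s\varrho^{-1/3}+O(s^2).
\end{equation}
Differentiation shows that $e_{\lambda,\varrho}(z)$ is strictly increasing in $\lambda$ for every unit vector $z\ne u$.

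\subsection{Identification of the flow}

\begin{proposition}\label{prop:flow}
Let $K$ be smooth with positive curvature, and let $\varphi_t$ solve \eqref{eq:flow} starting from its support function. Then $S_t\varphi_0=\varphi_t$ for $t<T(K)$, and $S_t\varphi_0(0)<0$ for $t>T(K)$.
\end{proposition}
\begin{proof}
Fix $t_1<T(K)$. We claim that, uniformly over $t\le t_1$ and unit vectors $u$,
\begin{equation}\label{eq:cons}
S_s\varphi_t(u)=\varphi_t(u)-\tfrac34s\varrho^{-1/3}+o(s)\qquad\text{as }s\to0,
\end{equation}
where $\varrho$ is the radius of curvature at the point with normal $u$. Move this point to the origin and rotate so that $u=(0,1)$. On the unit circle, $\varphi_t(z)=\frac12\varrho z_1^2+O(|z_1|^3)$ near $u$, and $\varphi_t>0$ away from $u$. Fix $\eta>0$. By compactness, all the choices below can be made uniformly in $t$ and $u$.

For the lower bound let $\varrho'=(1-\eta)\varrho$. We have $e_{\lambda,\varrho'}(z)\le\varrho'z_1^2/(2z_2)$ for $z_2>0$, and $e_{\lambda,\varrho'}\to0$ uniformly on the circle as $\lambda\to0$. So $e_{\lambda,\varrho'}\le\varphi_t$ for small $\lambda$. Now apply monotonicity and \eqref{eq:ell}.

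For the upper bound let $e_i=e_{i,(1+\eta)\varrho}$ for $i=1,2$. Near $u$ we have $\varphi_t\le e_2$, and away from $u$ we have $e_2>e_1$. Thus $\varphi_t+Ce_1\le(1+C)e_2$ for some $C$. Monotonicity and concavity give
\[
S_s\varphi_t(u)\le(1+C)S_se_2(u)-CS_se_1(u)=-\tfrac34s\big((1+\eta)\varrho\big)^{-1/3}+O(s^2).
\]
This proves \eqref{eq:cons}.

By \eqref{eq:flow} and \eqref{eq:cons}, for each $\eta>0$ and all small $s$ we have $\varphi_{t+(1+\eta)s}\le S_s\varphi_t\le\varphi_{t+(1-\eta)s}$. Iterating with Lemma~\ref{lem:semi} and letting $\eta\to0$ proves the first assertion. If $t>T(K)$, choose $t'<T(K)$ such that the body at time $t'$ lies in a disc of radius $r$ with $r^{4/3}<t-t'$. Then apply Lemmas~\ref{lem:semi} and~\ref{lem:disc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
(i) Choose a symmetric body $K'\subset K$, smooth with positive curvature, such that $T(K')>t$. Its evolution stays symmetric, so $S_t\varphi\ge0$. Traverse $\gamma$ a number $j\ge n/k$ of times, and cut the result into at most $Cjk/n$ pieces in $\mathcal P(n)$. By Lemma~\ref{lem:unif}(a) with $\varphi'=0$, each piece has $\A_\varphi\ge-\eta n$. The polygon through the cutting points is a sum of at most $Cjk/n$ triangles of diameter at most $3n$. By \eqref{eq:add} and \eqref{eq:tri}, $j\A_\varphi(\gamma)\ge-C\eta jk$. Apply this to both orientations of $\gamma$ and rename $\eta$.

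(ii) Fix $t'\in(T(K),t)$. Comparison with a smooth body containing $K$ gives $S_{t'}\varphi(0)<0$. So there are $M$ and $\delta>0$ such that, with probability tending to one, some closed $\gamma\in\mathcal P(Mn(t'))$ through the origin has $\A_\varphi(\gamma)\le-\delta n(t')$. Subdivide its sides and move its vertices into general position. With $\eta=\delta/(10M)$ we obtain a polygon in $[-n,n]^2$, with sides of length at most $1$, such that
\[
\A_\varphi(\gamma)+3\eta(k-2)<0 .
\]
At a self-crossing, $\gamma$ splits into two closed polygons with $k_1,k_2\ge3$ sides, where $k_1+k_2=k+2$. The left side of the display is additive under this splitting, so one of the two polygons satisfies the same inequality. Repeating, we reach a simple polygon. Finally, $3(k-2)\ge k$.
\end{proof}

\section{Lower bound on correlation length}\label{sec:lower}

This section proves Proposition~\ref{prop:drop}. Put $L=n(t)$, and work on the event \eqref{eq:tri}. We apply Proposition~\ref{prop:poly} to $K_\beta$ and its multiples, usually after dilating the plane by a factor of order $b$.

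Identify $A\subset\Z^2$ with the union of its unit squares. If $\Gamma$ is a closed polygon with $k$ sides of length at most $2b$, then
\begin{equation}\label{eq:round}
\|w_\Gamma-\mathbf 1_A\|_{L^1}\le Ckb^3\quad\Longrightarrow\quad\epsilon|W(\Gamma)-h(A)|\le C\epsilon^{1/4}kb^3=o(kb).
\end{equation}
Indeed, replace each side by a path of $O(b)$ dual edges. This changes $w_\Gamma$ by $O(kb)$ triangles of diameter $O(b)$. The new winding number is constant on unit squares, so \eqref{eq:tri} controls both differences.

\subsection{Zero temperature}

Let $t<T$. The boundary of any finite set is a union of closed dual paths. So by Proposition~\ref{prop:poly}(i), applied to a slightly smaller square, there is $\kappa>0$ such that w.o.p.\ $\epsilon|h(A)|\le(1-\kappa)|\partial A|$ for all $A\subset\Lambda_L$. Then both ground states are constant. Also, $A$ is a plus cluster under $\mu^-_{\Lambda_L}$ with probability at most $e^{-2\beta\kappa|\partial A|}$. There are at most $(CL)^{2j}$ sets with $|\partial A|=j$, and $\beta\gg\log L$. Summing proves (i).

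Let $t>T$. With probability at least $1/2$, Proposition~\ref{prop:poly}(ii) gives a simple polygon $\Gamma\subset[-L/4,L/4]^2$, with $k$ sides of length at most $b$, such that
\begin{equation}\label{eq:gain}
2m^*\epsilon W(\Gamma)\ge\tau(\Gamma)+ckb .
\end{equation}
This holds at every temperature. In the present case let $A$ be the set of sites inside $\Gamma$. Then $|\partial A|\le\tau(\Gamma)/2+Ck$, so \eqref{eq:round} gives $\epsilon|h(A)|>|\partial A|$. By symmetry, the minus ground state in $\Lambda_{L/2}$ contains a plus spin with probability at least $1/5$. By a union bound and monotonicity, $\m(L)\le1-cL^{-2}$. We saw above that $\m(n(t_0))\ge1-\exp(-c\epsilon^{-3/2})$, and (ii) follows.

\subsection{Linearization of the free energy}

In the rest of this section $\beta\in(\beta_c,\infty)$ is fixed. We use three facts about the pure model, whose measures we denote by $\mu^\pm_{\Omega,0}$. Contours are defined with a fixed rule for rounding corners.
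\begin{itemize}
\item[(Z1)] For all $\Omega$, $\mu^-_{\Omega,0}(\Arm^+(x,r))\le Ce^{-cr}$ \cite{CCS}.
\item[(Z2)] Let $\Omega$ be a box and $\Gamma$ a closed polygon with vertices on the dual lattice. The $\mu^-_{\Omega,0}$-probability that some contour visits these vertices in cyclic order is at most $e^{-\beta\tau(\Gamma)}$ \cite{Pf}; see also \cite[Section 3.4]{BIV}.
\item[(Z3)] If $|x-y|\le2b$, the two-point function of $x$ and $y$ at $\beta^*$, in the box of radius $4b$ around $x$ with free boundary condition, is at least $e^{-\beta\tau(y-x)-o(b)}$. This follows from the definition of $\tau$ by cutting the segment into pieces of large fixed length and using Griffiths' inequality.
\end{itemize}
By \eqref{eq:tri}, on any set of $O(b^2)$ sites the field changes probabilities by a factor $1+O(\epsilon^{3/20})$.

Tile $\Z^2$ by $b\times b$ blocks. Let $\nu(A)$ be the number of blocks containing an endpoint of an edge of $\partial A$, and put
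\[
D_R=\max_{\emptyset\ne A\subset\Lambda_R}\frac{|G_A-2m^*\epsilon h(A)|}{b\,\nu(A)} .
\]

\begin{lemma}\label{lem:lin}
Let $R\le L$. Suppose that with probability at least $1-L^{-3}$,
\begin{equation}\label{eq:mix}
\langle\sigma_v\rangle^+_{\Lambda_r(v)}-\langle\sigma_v\rangle^+_{\Lambda_R}\le e^{-cr}+L^{-3}\quad\text{whenever $r\ge20b$ and $\Lambda_r(v)\subset\Lambda_R$.}
\end{equation}
Then $D_R\le\epsilon^{1/10}$ w.o.p., uniformly in $R$.
\end{lemma}
\begin{proof}
The union of the blocks contained in $A$ differs from $A$ by at most $b^2\nu(A)$ sites, and its boundary consists of at most $4\nu(A)$ sides of blocks. Hence $|A|^{1/2}\le Cb\nu(A)$. Moreover, the lattice animal bound $\E\max_{A\subset\Lambda_L}|h(A)|/|\partial A|\le C(\log L)^{3/4}$ of \cite{DW}, applied to block sums, gives
\begin{equation}\label{eq:animal}
\E\max_{A\subset\Lambda_R}\frac{\epsilon|h(A)|}{b\,\nu(A)}\le C .
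\end{equation}
The first bound shows that $D_R$ is a $C\epsilon$-Lipschitz function of $h$. It is therefore enough to prove $\E D_R\le C\epsilon^{3/20}$.

We use the rotation of Maurey and Pisier \cite{Pis}. Let $h'$ be an independent copy of $h$, and let $h_\theta=h\cos\theta+h'\sin\theta$. The pair $(h_\theta,\partial_\theta h_\theta)$ has the law of $(h,h')$. Since $Z^-_A(h)=Z^+_A(-h)$, integrating over $\theta\in[0,\pi]$ gives
\[
\E D_R\le\pi\epsilon\,\E\max_A\frac1{b\,\nu(A)}\Big|\sum_{v\in A}\big(\langle\sigma_v\rangle^+_A-m^*\big)h'_v\Big| .
\]
The event that \eqref{eq:mix} or \eqref{eq:tri} fails for $h$ contributes $O(1/L)$. Off this event, put $a_v=\langle\sigma_v\rangle^+_{\Lambda_R}-m^*$ if $\Lambda_{20b}(v)\subset\Lambda_R$, and $a_v=0$ otherwise. By \eqref{eq:mix} with $r=20b$, comparison with zero field, and (Z1), we have $|a_v|\le C\epsilon^{3/20}$. By the contraction principle and \eqref{eq:animal}, the sums $\sum_Aa_vh'_v$ contribute at most $C\epsilon^{3/20}$.

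At most $C(r+b)^2\nu(A)$ sites of $A$ lie within distance $r$ of $A^c$. So \eqref{eq:mix} and monotonicity give
\[
\sum_{v\in A}|\langle\sigma_v\rangle^+_A-m^*-a_v|\le Cb^2\nu(A).
\]
Since $\epsilon\,\E\max_{\Lambda_R}|h'_v|\le\epsilon^{1/4}$, this remainder contributes at most $C\epsilon^{1/4}b\le C\epsilon^{3/20}$.
\end{proof}

\subsection{Absence of droplets before time $T$}

\begin{proof}[Proof of Proposition~\ref{prop:drop}(i)]
Orient a contour $\gamma$ of diameter at least $10b$ counterclockwise. Starting from one of its vertices, repeatedly mark the first vertex at distance at least $b$ from the last marked one. The marked vertices form a closed polygon $\Gamma$, the \emph{skeleton}, with $k$ sides of length at most $b+1$. We have $\tau(\Gamma)\ge ckb$ and $kb\ge c\operatorname{diam}\gamma$. Each arc of $\gamma$ between marked vertices has $O(b^2)$ edges and diameter $O(b)$. So \eqref{eq:round} applies to $\Gamma$ and the interior of $\gamma$. By Proposition~\ref{prop:poly}(i), applied to a multiple of $K_\beta$ slightly smaller than $K_\beta$, there is $\kappa>0$ such that w.o.p.\ all skeletons in our box $\Lambda_L$ satisfy
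\begin{equation}\label{eq:skel}
2m^*\epsilon|W(\Gamma)|\le(1-\kappa)\tau(\Gamma).
\end{equation}

We prove by induction on $R\le L$ that $D_R\le\epsilon^{1/10}$ w.o.p. For $R=0$, the hypothesis \eqref{eq:mix} is void. Suppose the claim holds for $R$, and let $\mu=\mu^-_{\Lambda_{R+1}}$ and $\mu_0=\mu^-_{\Lambda_{R+1},0}$. The event $E_\gamma$ that $\gamma$ is a contour with plus spins on its inner side prescribes the spins on a set $S$ of sites next to $\gamma$. Let $S'$ be the part of $S$ inside $\gamma$. Let $A$ be the rest of the interior, so that $A\subset\Lambda_R$ and $\nu(A)\le Ck$. Flipping the interior gives
\[
\frac{\mu(E_\gamma)}{\mu_0(E_\gamma)}=\exp\big(\beta G_A+2\beta\epsilon h(S')\big)\,\frac{\mu(\sigma\equiv-1\text{ on }S)}{\mu_0(\sigma\equiv-1\text{ on }S)} .
\]
Write both probabilities on the right as products of $|S|\le Ckb^2$ conditional probabilities. Each factor has the form $\mu^-_\Omega(\sigma_v=-1)$. It increases when $\Omega$ is replaced by $\Omega\cap\Lambda_b(v)$. We can then remove the field, and restore $\Omega$ using (Z1) and Lemma~\ref{lem:screen}, at the cost of a factor $1+O(\epsilon^{3/20})$. So the last ratio is at most $e^{o(kb)}$.

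By the induction hypothesis, \eqref{eq:round} and \eqref{eq:skel}, w.o.p.\ we get
\[
\mu(E_\gamma)\le\mu_0(E_\gamma)\exp\big(\beta(1-\kappa)\tau(\Gamma)+o(kb)\big)
\]
for all such $\gamma$. At most two contours pass through a given dual vertex. So by (Z2), the sum of $\mu(E_\gamma)$ over contours with skeleton $\Gamma$ is at most $e^{-ckb}$. The contours surrounding a given site have at most $(Ckb)^2(Cb^2)^k$ skeletons with $k$ sides. On $\Arm^+(x,r)$, a contour of diameter at least $r$, with plus spins on its inner side, surrounds a site of $\Lambda_r(x)$. Summing, we obtain $\mu(\Arm^+(x,r))\le e^{-cr}$ for $r\ge10b$, with $c$ independent of $R$. The mirror image holds as well.

Lemma~\ref{lem:screen} now gives \eqref{eq:mix} for $R+1$, and Lemma~\ref{lem:lin} closes the induction. The failure probability does not accumulate, because Lemma~\ref{lem:lin} only asks for probability $1-L^{-3}$. We have proved the arm bound in $\Lambda_L$, hence in its subsets. As in the bound on $a_v$ above, it follows that $\m(L)\to m^*$.
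\end{proof}

\subsection{Presence of droplets after time $T$}

\begin{proof}[Proof of Proposition~\ref{prop:drop}(ii)]
Suppose that $\m(n(t_0))-\m(L)<L^{-10}$. By Markov's inequality, with probability at least $1-L^{-4}$ every $v\in\Lambda_{L/2}$ satisfies $\langle\sigma_v\rangle^+_{\Lambda_{n(t_0)}(v)}-\langle\sigma_v\rangle^+_{\Lambda_L(v)}\le L^{-3}$. Together with part (i) at time $t_0$, this gives \eqref{eq:mix} for $R=L/2$. So $D_{L/2}\le\epsilon^{1/10}$ w.o.p.

Take a simple polygon $\Gamma$ as in \eqref{eq:gain}. Let $U$ be the set of sites within distance $20b$ of $\Gamma$. Let $I$ and $O$ be the remaining sites inside and outside $\Gamma$, and let $V=I\cup U$. Then $\nu(V)\le Ck$, and \eqref{eq:round} yields
\begin{equation}\label{eq:big}
|G_V|\ge\tau(\Gamma)+ckb-o(kb).
\end{equation}
On the other hand, we can bound $G_V$ by \eqref{eq:osc}. Removing the field in $U$ changes $G^\pm$ by at most $2\epsilon^{1/4}|U|=o(kb)$. At zero field, $|G^\pm|=-\beta^{-1}\log\Phi$, where $\Phi$ is the probability that $I$ is not connected to $O$ in the wired random-cluster model on $U$.

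Round the vertices of $\Gamma$ to dual vertices $x_i$. Suppose that each $x_i$ is joined to $x_{i+1}$ by a dual path in the box of radius $4b$ around $x_i$. These paths form a closed curve with the same winding numbers as $\Gamma$ on $I\cup O$, so they separate $I$ from $O$. By FKG, comparison of boundary conditions, duality and (Z3), we get $\Phi\ge e^{-\beta\tau(\Gamma)-o(kb)}$. Thus $|G_V|\le\tau(\Gamma)+o(kb)$, which contradicts \eqref{eq:big}.
\end{proof}

\section{Upper bound on correlation length}\label{sec:upper}

This section proves Proposition~\ref{prop:freeze}. Define
\[
q(r,R)=\E\mu^-_{\Lambda_R}(\Arm^+(o,r)),\qquad p(r,R)=\E\mu^-_{\Lambda_R}(\Wall^+(o,r)),\qquad q(r)=q(r,8r).
\]
Lemma~\ref{lem:screen} gives
\begin{equation}\label{eq:mq}
\m(2r)-\m(4r)\le2q(r).
\end{equation}
Let $\ell_1$ be the least power of $2$ with $\m(\ell_1)<m^*/2$. We first compare $\ell_1$ with the scales at which arms occur. Su and Sun \cite{SS} make a related comparison for the random-bond Potts model.

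\subsection{From arms to walls}

We use the Russo--Seymour--Welsh theorem of K\"ohler-Schindler and Tassion \cite[Theorem 1]{KST}. Consider a positively associated bond percolation on $\Z^2$ that is invariant under the symmetries of the lattice. If $[-8j,8j]\times[-j,j]$ is crossed in the short direction with probability $x$, then it is crossed in the long direction with probability at least $\Psi(x)$, for a universal homeomorphism $\Psi$ of $[0,1]$. We need the bound $\Psi(x)\ge cx^C$. This is not part of the statement in \cite{KST}, but it is given by the proof there. That proof builds $\Psi$ from finitely many powers and maps of the form $x\mapsto1-(1-x)^a$, which come from positive association and the square-root trick.

\begin{lemma}\label{lem:rsw}
For $R\ge4r\ge C$, we have $p(r,3R)\ge c\,q(r,R)^C$.
\end{lemma}
\begin{proof}
Attach to each site two independent Poisson processes of up and down marks, each mark carrying a uniform label $u\in[0,1]$. Let $\pi_v$ be the conditional probability of a plus spin at $v$ given its neighbors. An up mark sets the spin to plus if $u\le\pi_v$, and a down mark sets it to minus if $u\le1-\pi_v$. Run these dynamics from time $-\infty$ in each finite $\Omega$, with minus boundary condition. At time $0$ we get samples $\sigma_\Omega\sim\mu^-_\Omega$. They increase with $\Omega$, with $h$ and with the up marks, and they decrease with the down marks.

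The field $\omega(v)=\sigma_{\Lambda_{2R}(v)}(v)$ is invariant in law. It is positively associated by Harris' inequality for Gaussian variables and Poisson processes. On $\Lambda_R$ it satisfies $\sigma_{\Lambda_R}\le\omega\le\sigma_{\Lambda_{3R}}$. Apply the theorem above to the edges with $\omega=+1$ at both ends, with $j=\lfloor r/3\rfloor$. An arm crosses one of four rectangles in the short direction, and four long crossings form a wall.
\end{proof}

\subsection{The gain from the random field}

The next two lemmas are a version of the multi-scale construction of \cite[Section 3]{DW}, in which the microscopic perimeter is replaced by the cost of walls.

\begin{lemma}\label{lem:gain}
Suppose $\m(4N)\ge m^*/2$ and $O^c\subset\Lambda_{2N}$. Let $A$ be a set at distance at least $2$ from $I\cup O$. Then
\[
\tfrac12\big(\E\T(I\cup A,O)+\E\T(I,O\cup A)\big)\ge\E\T(I,O)+c\epsilon|A|^{1/2}.
\]
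\end{lemma}
\begin{proof}
The difference $F^{+-}-F^{++}$ is increasing in $h$. Let $a_1$ be its limit as the field on $A$ tends to $+\infty$. The difference $F^{+-}-F^{--}$ is decreasing in $h$. Let $a_2$ be its limit as the field on $A$ tends to $-\infty$. With $G=F^{--}-F^{++}=G_U$, we have
\[
F^{+-}-\tfrac12(F^{++}+F^{--})\le\min\{a_1-G/2,\ a_2+G/2\}.
\]
By symmetry the left side has mean $\E\T(I,O)/2$. Likewise $2\E a_1=\E\T(I\cup A,O)$ and $2\E a_2=\E\T(I,O\cup A)$. Both $a_1$ and $a_2$ are independent of $g=h(A)/|A|^{1/2}$. Use the first term of the minimum if $g>0$ and the second otherwise. It remains to show that $\E[G\operatorname{sgn}g]\ge c\epsilon|A|^{1/2}$.

The function $f(x)=\E[G\mid g=x]$ satisfies $0\le f'\le2\epsilon|A|^{1/2}$ and $\E f'(g)\ge m^*\epsilon|A|^{1/2}$. Hence $\int_{-C}^Cf'\ge c\epsilon|A|^{1/2}$. Finally, $\E[G\operatorname{sgn}g]=\int f'(x)\P(g>|x|)\,dx$.
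\end{proof}

\begin{lemma}\label{lem:DW}
Let $Y=-\beta^{-1}\log\mu^-_{\Lambda_{24r}}(\Wall^+(o,r))$. If $\E Y\le s\epsilon r$ with $r,s\ge1$, then $\ell_1\le r\exp(Cs^{4/3})$.
\end{lemma}
\begin{proof}
Let $\delta=c_0s^{-2/3}$ with $c_0$ small, and put $J=\lfloor\delta^{-2}\rfloor$, $N=10^5\,8^J\delta^{-2}r$ and $w_j=8^{-j}N$. It suffices to rule out $\m(4N)\ge m^*/2$, so assume this inequality.

Take fair signs $\chi_{j,i}$, for $0\le j<J$ and $0\le i<8^j$, independent of each other and of $h$. On $[0,N]$ define $f_0=0$ and
\[
f_{j+1}(x)=f_j(x)+\delta\sum_i\chi_{j,i}\big(w_j/2-|x-x_{j,i}|\big)_+,\qquad x_{j,i}=(i+\tfrac12)w_j .
\]
Then $|f_J'|\le1/\delta$, $\E|f_J'|\le1$ and $|f_J-f_{j+1}|\le\delta w_j/14$. The polygon $P=\{0\le x\le N,\ -N\le y\le f_J(x)\}$ has mean perimeter at most $CN$. Let
\[
A_{j,i}=\{(x,y)\in\Z^2:|x-x_{j,i}|\le w_j/8,\ |y-f_j(x)|\le\delta w_j/8\},
\]
so that $|A_{j,i}|\ge c\delta w_j^2$. This set lies inside $P$ if $\chi_{j,i}=1$ and outside $P$ otherwise. Its vertical distance to the graph of $f_J$ is at least $\delta w_j/6$. Hence its distance to $\partial P$ is at least $\delta^2w_j/100\ge100r$.

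Start from $I=\emptyset$ and $O=\Lambda_{2N}^c$. In lexicographic order, add $A_{j,i}$ to $I$ if $\chi_{j,i}=1$ and to $O$ otherwise. Neither $A_{j,i}$ nor the current sets depend on $\chi_{j,i}$, and either sign leads to final sets that are far apart. So $A_{j,i}$ is far from both current sets, and Lemma~\ref{lem:gain} applies at each step. For the final sets it gives
\[
\E\T(I,O)\ge c\epsilon\sum_{j<J}8^j\delta^{1/2}w_j\ge c\epsilon\delta^{-3/2}N .
\]

Now cover the sites near $\partial P$ by at most $C|\partial P|/r$ boxes $\Lambda_r(y_k)$ centered near $\partial P$. If $\sigma'$ satisfies every $\Wall^+(y_k,r)$, then $I\nlr O$. By Lemma~\ref{lem:rep}(a), FKG and monotonicity, $\T(I,O)$ is at most the sum of the corresponding translates of $Y$. Thus $\E\T(I,O)\le Cs\epsilon N$. For small $c_0$ the two bounds are incompatible.
\end{proof}

\begin{proposition}\label{prop:q}
We have $\ell_1=n(T+o(1))$ and
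\begin{equation}\label{eq:q}
q(r)\le C\exp\big(-c(\log(\ell_1/r))^{3/2}\big)\qquad\text{for }\epsilon^{-3}\le r\le\ell_1 .
\end{equation}
Moreover, $q(r_1)\ge c$ for some $r_1\in[c\ell_1,\ell_1]$.
\end{proposition}
\begin{proof}
Suppose that $r\ge\epsilon^{-3}$ and $q(r)\ge e^{-k}$, where $1\le k\le\epsilon^{-4}$. By Lemma~\ref{lem:rsw}, $\P(Y\le Ck/\beta)\ge e^{-Ck}$. The function $Y$ is $C\epsilon r$-Lipschitz in $h$. So Gaussian concentration gives $\E Y\le Ck/\beta+C\epsilon r\sqrt k\le C\epsilon r\sqrt k$. By Lemma~\ref{lem:DW},
\begin{equation}\label{eq:k}
\ell_1\le r\exp(Ck^{2/3}).
\end{equation}

Let $t>T$. By Proposition~\ref{prop:drop}(ii) with $t_0=T/2$ and \eqref{eq:mq}, some $r\in[\epsilon^{-3},n(t)]$ has $q(r)\ge n(t)^{-11}$. Thus $\ell_1\le n(t)\exp(C\epsilon^{-8/9})$. Together with Proposition~\ref{prop:drop}(i), this gives $\ell_1=n(T+o(1))$.

The contrapositive of \eqref{eq:k} now gives \eqref{eq:q}. By \eqref{eq:mq} and Proposition~\ref{prop:drop}(i), the sum of $2q(r)$ over powers of $2$ in $[\epsilon^{-3},\ell_1]$ is at least $m^*/2-o(1)$. By \eqref{eq:q}, boundedly many terms next to $\ell_1$ carry half of this amount.
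\end{proof}

\subsection{Walls forced by the field}

Lemma~\ref{lem:rsw} now produces walls at scale $\ell_1$ with probability bounded below, but they could be due to thermal noise. We show that a small shift of the field makes them nearly certain.

\begin{proof}[Proof of Proposition~\ref{prop:freeze}]
Let $\ell=\ell_1/M$, where $M$ is a large fixed power of $2$. Put $\rho=\lceil\ell^{0.9}\rceil$ and $\Omega=\Lambda_{48\ell_1}$. Diameters are measured in the supremum norm.

\smallskip\noindent\textbf{Step 1: a wall around every box of size $\rho$.}
Suppose a minus cluster has diameter in $[3r,6r)$. Then for some $x\in r\Z^2$ it lies in $\Lambda_{7r}(x)$ and realizes $\Arm^-(x,r)$. Exploring first the minus clusters that meet $\Lambda_{8r}(x)^c$, we see that under $\E\mu^+_{\Lambda_{8\ell}}$ this has probability at most $q(r)$ for each $x$. So a minus path of diameter at least $\rho$ exists with probability at most $C\sum_r(\ell/r)^2q(r)$, summed over powers of $2$ in $[\rho/6,8\ell]$. By \eqref{eq:q} this is at most $1/4$ once $M$ is large. Thus with $\P$-probability at least $1/2$,
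\[
\mu^+_{\Lambda_{8\ell}}(\text{no minus path has diameter at least }\rho)\ge1/2 .
\]
An arm at scale $r_1$ contains an arm at scale $4\ell$ around one of boundedly many centers. So $q(4\ell,16\ell_1)\ge c$. By Lemma~\ref{lem:rsw}, $\mu^-_\Omega(\Wall^+(o,4\ell))\ge c$ with $\P$-probability at least $c$.

These two events are increasing in $h$, so they occur together with probability at least $c$. On their intersection, Lemma~\ref{lem:screen} shows that with $\mu^-_\Omega$-probability at least $c$ there is no minus path of diameter at least $\rho$ in $\Lambda_{4\ell}$. Hence
\begin{equation}\label{eq:local}
\mu^-_\Omega(\Wall^+(x,\rho))\ge c\qquad\text{for all }x\in\Lambda_\ell .
\end{equation}
Since $2\rho\le n(0.95T)$, Proposition~\ref{prop:drop}(i) allows us to assume also that
\begin{equation}\label{eq:margin}
\mu^+_{\Lambda_{2\rho}(x)}(\Arm^-(x,\rho/8))\le e^{-c\beta\rho}\qquad\text{for all }x\in\Lambda_\ell .
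\end{equation}

\smallskip\noindent\textbf{Step 2: shifting the field.}
Fix such a field and $x\in\Lambda_\ell$. Let $B=\Lambda_\rho(x)$ and $\Sigma=\sum_{v\in B}\sigma_v$. Let $\nu_s$ and $\nu'_s$ be the measures $\mu^-_\Omega$ and $\mu^+_{\Lambda_{2\rho}(x)}$ in the field $h+s\mathbf 1_B$. Then $\nu'_s$ dominates $\nu_s$ on $B$. By \eqref{eq:local} and Lemma~\ref{lem:screen},
\[
\beta\epsilon\int_0^{1/\ell}\big(\nu'_s(\Sigma)-\nu_s(\Sigma)\big)\,ds=\log\frac{\nu'_0(e^{\beta\epsilon\Sigma/\ell})}{\nu_0(e^{\beta\epsilon\Sigma/\ell})}\le C .
\]
So for some $s\in[0,1/\ell]$, a monotone coupling of $\nu_s$ and $\nu_s'$ has on average at most $C\ell/\epsilon$ disagreements in $B$. Choose a layer $\{v:|v-x|_\infty=j\}$, with $\rho/2\le j\le\rho$, on which the number $D$ of disagreements has mean at most $C\ell/(\epsilon\rho)\le\ell^{0.11}$. Changing $D$ spins on the layer changes conditional probabilities inside it by a factor at most $e^{16\beta D}$. Markov's inequality and \eqref{eq:margin} give
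\[
\nu_s(\Arm^-(x,\rho/8))\le\ell^{-0.69}+e^{16\beta\ell^{0.8}}e^{-c\beta\rho}\le2\ell^{-0.69}.
\]
By monotonicity, the same bound holds for $\mu^-_\Omega$ in the field $h+\ell^{-1}\mathbf 1_\Omega$.

Cover $\Lambda_\ell$ by $C\ell^{0.2}$ boxes $\Lambda_{\rho/8}(x)$. A union bound shows that $h+\ell^{-1}\mathbf 1_\Omega\in E$, with $C_1=48M$. The shift has bounded Euclidean norm, so the Cameron--Martin formula and the Cauchy--Schwarz inequality give $\P(E)\ge c_1$.
\end{proof}

\section{Exponential decay}\label{sec:decay}

This section proves Proposition~\ref{prop:decay}. For $r\ge2\ell$ let
\[
J(r)=\E\T(\Lambda_\ell,\Lambda_r^c).
\]
This is non-increasing and at most $C\ell$. It will play the role that $\m$ plays in the argument of \cite{AW}.

\subsection{A random field at scale $\ell$}

Call $Q_x=\Lambda_{C_1\ell}(x)$ a \emph{cell}. Let $E_x$ be the translate of $E$ by $x$, let $p=\P(E)$, and put
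\[
\zeta_x(h)=\big(\mathbf 1_{E_x}(h)-\mathbf 1_{E_x}(-h)\big)/p .
\]
This is an odd increasing function of the field in $Q_x$, bounded by $1/p\le1/c_1$.

\begin{lemma}\label{lem:zeta}
Let $\Omega\supset Q_x$, and let $\E_x$ denote integration over the field in $Q_x$ only. Then
\[
\E_x[G_\Omega\zeta_x]\ge\E_x\T(\Lambda_\ell(x),\Omega^c)-C\ell^{-1/3}/\beta .
\]
\end{lemma}
\begin{proof}
Define $G^\pm$ by \eqref{eq:osc} with $I=\Lambda_\ell(x)$. On $E_x$, Lemma~\ref{lem:screen} gives
\[
G^+-G_\Omega=\frac1\beta\log\frac{\mu^+_\Omega(\sigma\equiv1\text{ on }I)}{\mu^-_\Omega(\sigma\equiv1\text{ on }I)}\le-\frac1\beta\log\mu^-_\Omega(\Wall^+(x,\ell))\le\frac{2\ell^{-1/3}}\beta .
\]
By Harris' inequality, $\E_x[G^+\mid E_x]\ge\E_xG^+$. Subtract the mirror image of the resulting bound on $\E_x[G_\Omega\mid E_x]$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $r\ge100\ell$ and $\theta=(r/\ell)J(r/10)$. If $r\le r'\le r''-0.4r$, then $\E\T(\Lambda_{r'},\Lambda_{r''}^c)\le C(r''/r)\theta$. Moreover, for any event $\mathcal B$,
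\[
\E[\T(\Lambda_r,\Lambda_{2r}^c)\mathbf 1_{\mathcal B}]\le C\theta\,\P(\mathcal B)^{1/2}.
\]
\end{lemma}
\begin{proof}
Cover the middle layer of the annulus by $Cr''/\ell$ boxes $\Lambda_\ell(y_j)$. An open crossing joins one of them to $\Lambda_{r/10}(y_j)^c$. By Lemma~\ref{lem:rep}(a) and (b),
\[
\T(\Lambda_{r'},\Lambda_{r''}^c)\le\sum_j\T(\Lambda_\ell(y_j),\Lambda_{r/10}(y_j)^c),
\]
which gives the first claim. Next, $\T(\Lambda_r,\Lambda_{2r}^c)$ is bounded by each of the independent variables $\T(\Lambda_r,\Lambda_{1.4r}^c)$ and $\T(\Lambda_{1.5r},\Lambda_{2r}^c)$. So it exceeds $x$ with probability at most $(C\theta/x)^2$. Integrate the minimum of this bound and $\P(\mathcal B)$ over $x$.
\end{proof}

\subsection{Obstructions at larger scales}

\begin{proposition}\label{prop:hole}
For every $A\ge1$ there are $c_2,C_2>0$ such that the following holds for small $\epsilon$. If $100C_1\ell\le r\le\ell^{1.1}$ and $J(r/10)\le AJ(3r)$, then
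\begin{equation}\label{eq:hole}
\E\PP_{\Lambda_{C_2r}}(\Lambda_r\nlr\Lambda_{2r}^c)\ge c_2 .
\end{equation}
\end{proposition}
\begin{proof}
In this proof $c$ and $C$ do not depend on $A$. Let $\theta$ be as in Lemma~\ref{lem:cover}. If $\theta\le1/\beta$, the claim follows from that lemma, Lemma~\ref{lem:rep} and Jensen's inequality. So assume $\theta>1/\beta$. Then the error term in Lemma~\ref{lem:zeta} is at most $C\ell^{-1/3}\theta\le J(3r)/4$.

\smallskip\noindent\textbf{Step 1: tilting the cells.}
For an integer $k$ to be chosen, take $k^2$ disjoint and non-adjacent boxes $\Omega_i=\Lambda_{2r}(x_i)$ in $\Lambda_{5kr}$. Let $\Omega=\Lambda_{10kr}$. In each $\Lambda_r(x_i)$ choose $N$ disjoint cells, where $N$ is of order $(r/\ell)^2$. For $0\le u\le s:=p/(2\sqrt N)$, let $\P_u$ have density $\prod_y(1+u\zeta_y)$ with respect to $\P$, the product running over all chosen cells.

Let $Q_x$ be a cell in $\Omega_i$, and write $\T_x=\T(\Lambda_\ell(x),\Omega_i^c)$. Below, products run over the other cells in $\Omega_i$. Since $\T_x$ is even and each $\zeta_y$ is odd, the inequality of arithmetic and geometric means gives
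\[
\E\Big[\T_x\prod_{y\ne x}(1+u\zeta_y)\Big]\ge\E\Big[\T_x\prod_{y\neq x}(1-u^2\zeta_y^2)^{1/2}\Big]\ge\tfrac78J(3r).
\]
By Lemma~\ref{lem:zeta}, therefore, $\frac d{du}\E_uG_{\Omega_i}\ge NJ(3r)/2$.

The density of $\P_s$ is increasing. So we can couple $h\sim\P$ and $\tilde h\sim\P_s$ with $\tilde h\ge h$ and with equality outside the cells. Put $X_i=G_{\Omega_i}(\tilde h)-G_{\Omega_i}(h)$. The derivative bound and \eqref{eq:osc} give
\begin{equation}\label{eq:X}
\E X_i\ge c\theta/A,\qquad0\le X_i\le\T(\Lambda_r(x_i),\Omega_i^c).
\end{equation}

\smallskip\noindent\textbf{Step 2: walls make the gains add up.}
Indicate the field by a second subscript. Let $\mathcal E$ be the event that
\[
\mu^+_{\Omega,h}\Big(\bigcap_i\Wall^+(x_i,r)\Big)\ge\tfrac12\quad\text{and}\quad\mu^-_{\Omega,\tilde h}\Big(\bigcap_i\Wall^-(x_i,r)\Big)\ge\tfrac12 .
\]
The functions $f_i=\exp(\beta\epsilon\sum_{v\in\Lambda_r(x_i)}(\tilde h_v-h_v)\sigma_v)$ are increasing, and
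\[
e^{\beta(G_\Omega(\tilde h)-G_\Omega(h))}=\mu^+_{\Omega,h}\Big(\prod_if_i\Big)\,\mu^-_{\Omega,\tilde h}\Big(\prod_if_i^{-1}\Big).
\]
By Lemma~\ref{lem:screen} and its mirror image, on $\mathcal E$ the right side is at least $\frac14\prod_ie^{\beta X_i}$. By \eqref{eq:osc}, on $\mathcal E$ we therefore have
\[
\sum_iX_i\le\T(\Lambda_{5kr},\Omega^c)+2/\beta .
\]
Taking expectations, and using \eqref{eq:X}, Lemma~\ref{lem:cover} and $1/\beta<\theta$, we get
\[
k^2\big(c/A-C\,\P(\mathcal E^c)^{1/2}\big)\le Ck .
\]
Choose $k$ to be a large multiple of $A$. Then $\P(\mathcal E^c)\ge c/A^2$.

\smallskip\noindent\textbf{Step 3: removing the tilt.}
By the last bound, for some $i$ either $\E\mu^+_{\Omega,h}(\Arm^-(x_i,r))$ or $\E\mu^-_{\Omega,\tilde h}(\Arm^+(x_i,r))$ is bounded below in terms of $A$. The density of $\P_s$ has second moment at most $e^{k^2/4}$. So by symmetry in the first case, and by Cauchy--Schwarz in the second, $q(r,20kr)$ is bounded below in terms of $A$. By Lemma~\ref{lem:rsw}, so is $p(r,60kr)$. If $\sigma'$ satisfies $\Wall^+(o,r)$, then $\Lambda_r\nlr\Lambda_{2r}^c$. This proves \eqref{eq:hole} with $C_2=60k$.
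\end{proof}

\subsection{Tortuosity and conclusion}

The rest of the proof follows the strategy of \cite{DX,AHP}: obstructions make open paths long, and long paths force fast decay. Our obstructions are only available at selected scales, so we prove the form of the Aizenman--Burchard estimate \cite{AB} that we need. Let $U=\Lambda_{4L}\setminus\Lambda_L$ and $\mathcal M=\Lambda_{3L}\setminus\Lambda_{2L}$.

\begin{lemma}\label{lem:tort}
Given $c_2$ and $C_2$, there is $\alpha>0$ such that the following holds for small $\epsilon$. Suppose \eqref{eq:hole} holds at scales $r_1,\dots,r_k\ge\ell$, where $r_{j+1}\ge\epsilon^{-3}r_j$ and $\epsilon^{-3}r_k\le L\le\ell^2$. Then with $\E\PP_U$-probability at least $1-L^{-10}$, every open path crossing $\mathcal M$ has length at least $(1+\alpha/2)^kL$.
\end{lemma}
\begin{proof}
Fix $r=r_j$. Call a site $x$ within distance $r$ of $\mathcal M$ \emph{free} if $\Lambda_r(x)\lr\Lambda_{2r}(x)^c$. By Lemma~\ref{lem:rep}(b) and independence of the field, $N$ given sites at mutual distance at least $4C_2r$ are all free with probability at most $(1-c_2)^N$.

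Let $M$ be a large constant and $\alpha=M^{-3}$. We claim that the following holds with probability at least $1-e^{-c\epsilon^{-2}}$. If a curve joins two sites at distance $D\ge\epsilon^{-2}r$, and all sites within distance $r/2$ of it are free, then its length is at least $(1+\alpha)D$.

To see this, fix the endpoints and choose coordinates in which they are $(0,0)$ and $(D,0)$. Consider a shorter curve. For $i\le N:=\lfloor D/(Mr)\rfloor$, let $(iMr,y_i)$ be its first point with abscissa $iMr$. At least $N/2$ of the arcs between consecutive such points have length at most $(1+4\alpha)Mr$. Each of these arcs stays within $3\sqrt\alpha Mr\le r/10$ of the horizontal line through its starting point.

Round the $y_i$ to multiples of $r/10$. Since $\sum_i|y_{i+1}-y_i|\le2D$, there are at most $(CM)^N$ choices for the rounded sequence and the set of short arcs. Each choice determines at least $NM/(20C_2)$ sites, at mutual distance at least $4C_2r$, that must be free. For large $M$ the total probability is at most $e^{-N}$. Summing over endpoints proves the claim.

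Assume that the conclusion of the claim holds for all $j$. Let $\pi$ be an open path in $\mathcal M$ that crosses it. Every site within distance $r_j$ of $\pi$ is free at scale $r_j$. Put $d_0=1$ and $d_j=\epsilon^{-2}r_j$. We show by induction that a subpath with endpoints at distance $D\ge d_j$ has length at least $(1+\alpha/2)^jD$. The case $j=0$ is clear.

For $j\ge1$, cut the subpath each time it first gets distance $d_{j-1}$ away from the previous cut. The polygon through the cuts and the final point stays within $r_j/4$ of $\pi$. So its length is at least $(1+\alpha)D$. Its last side has length at most $d_{j-1}+1\le\alpha D/2$, and the induction hypothesis applies to the pieces of $\pi$ corresponding to all its other sides. This completes the induction.
\end{proof}

\begin{lemma}\label{lem:step}
Suppose that, with $\E\PP_U$-probability at least $1-L^{-10}$, every open path crossing $\mathcal M$ has length at least $2\epsilon^{-2}L$. Then $\m(5L)\le C\epsilon\,\m(L/2)+C\epsilon^{-1}L^{-10}$.
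\end{lemma}
\begin{proof}
Explore the open cluster of $O=\Lambda_{4L}^c$ as follows. To \emph{process} a reached site means to examine all its unexamined edges. Reached sites outside $\Lambda_{3L}$ are processed at once. Those in $\mathcal M$ are processed in rounds, one generation per round. Those in $\Lambda_{2L}$ are never processed. Let $F_j$ be the set of reached but unprocessed sites after round $j$.

If the coins of all unexamined edges at $F_j$ fail, then $\Lambda_L\nlr O$. There are at most $4|F_j|$ such coins, and they are independent of the exploration so far. By Lemma~\ref{lem:rep}(a) and Jensen's inequality,
\[
\T(\Lambda_L,O)\le16\,\PP_U(|F_j|),
\]
where the right side denotes an expectation.

The sets $F_j\cap\mathcal M$ are disjoint. Each site of $\mathcal M$ is connected to $O$ with averaged probability at most $\m(L/2)$, by Lemma~\ref{lem:rep}. For $j\le\epsilon^{-2}L$, the set $F_j\cap\Lambda_{2L}$ is empty unless there is a short crossing, and it always has at most $CL$ elements. Averaging over these $j$ gives
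\[
\E\T(\Lambda_L,O)\le C\epsilon^2L\,\m(L/2)+CL^{-9}.
\]
Compare this with Lemma~\ref{lem:rep}(c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
We may assume $\eta\le0.1$. Let $\eta'=\eta/4$ and $L_*=\lceil\ell^{1+3\eta'}\rceil$. We first show that
\begin{equation}\label{eq:crit}
\m(L_*)\le L_*^{-2}.
\end{equation}
If $J(\ell^{1+\eta'})\le\ell^{-3}$, this follows from Lemma~\ref{lem:rep}(c).

Otherwise consider the scales $r=100C_1\ell\cdot30^i$ with $3r\le\ell^{1+\eta'}$. There are at least $c\log\ell$ of them. The ratios $J(r/10)/J(3r)$ are at least $1$, and their product telescopes to at most $C\ell^4$. So half of these ratios are bounded by a constant $A=A(\eta)$, and \eqref{eq:hole} holds at the corresponding scales. Among them we can select $k\ge c\log\ell/\log(1/\epsilon)$ scales with consecutive ratios at least $\epsilon^{-3}$. Since $\log\ell$ is of order $\epsilon^{-4/3}$, we have $(1+\alpha/2)^k\ge2\epsilon^{-2}$. Lemmas~\ref{lem:tort} and~\ref{lem:step} then give
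\[
\m(10L)\le C\epsilon\,\m(L)+L^{-9}\qquad\text{for }\ell^{1+2\eta'}\le L\le L_* .
\]
Iterate this $j=\lceil10\log\ell/\log(1/\epsilon)\rceil$ times. Since $10^j\le\ell^{\eta'}$ and $(C\epsilon)^j\le\ell^{-9}$, we obtain \eqref{eq:crit}.

It remains to apply a standard finite-size argument. Write $L=L_*$, and call $x\in L\Z^2$ \emph{bad} if $\Lambda_L(x)\lr\Lambda_{4L}(x)^c$. A union bound over the sites at distance $2L$ from $x$ shows that $x$ is bad with $\E\PP_{\Lambda_{5L}(x)}$-probability at most $CL\,\m(L)\le C/L$.

Let $N\ge20L$ and $j=\lceil N/(2L)\rceil$. An open path from $o$ to $\Lambda_N^c$ yields a self-avoiding sequence of $j$ bad points. This sequence starts at $o$, moves by horizontal, vertical or diagonal steps in $L\Z^2$, and has all its boxes $\Lambda_{5L}(x)$ inside $\Lambda_N$. There are at most $8^j$ such sequences, and each contains $cj$ points whose boxes are disjoint and non-adjacent. By Lemma~\ref{lem:rep},
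\[
\m(N)\le8^j(C/L)^{cj}\le e^{-N/(2L)}.
\]
Since $20L\le\ell^{1+\eta}$, the proof is complete.
\end{proof}

\small
\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99, 1999.
\bibitem{AHP} M.~Aizenman, M.~Harel and R.~Peled. Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.} 180, 2020.
\bibitem{AP} M.~Aizenman and R.~Peled. A power-law upper bound on the correlations in the 2D random field Ising model. \emph{Comm. Math. Phys.} 372, 2019.
\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130, 1990.
\bibitem{AGLM} L.~Alvarez, F.~Guichard, P.-L.~Lions and J.-M.~Morel. Axioms and fundamental equations of image processing. \emph{Arch. Rational Mech. Anal.} 123, 1993.
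\bibitem{And} B.~Andrews. Contraction of convex hypersurfaces by their affine normal. \emph{J. Differential Geom.} 43, 1996.
\bibitem{BN} Y.~Bar-Nir. Upper and lower bounds for the correlation length of the two-dimensional random-field Ising model. arXiv:2205.01522.
\bibitem{BIV} T.~Bodineau, D.~Ioffe and Y.~Velenik. Rigorous probabilistic analysis of equilibrium crystal shapes. \emph{J. Math. Phys.} 41, 2000.
\bibitem{Cha} S.~Chatterjee. On the decay of correlations in the random field Ising model. \emph{Comm. Math. Phys.} 362, 2018.
\bibitem{CCS} J.~T.~Chayes, L.~Chayes and R.~H.~Schonmann. Exponential decay of connectivities in the two-dimensional Ising model. \emph{J. Stat. Phys.} 49, 1987.
\bibitem{CMR} L.~Chayes, J.~Machta and O.~Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.
\bibitem{COP} X.~Cheng, F.~Otto and M.~Palmieri. Asymptotics of a planar isoperimetric problem with a white-noise volume term. arXiv:2609.08726.
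\bibitem{DHX} J.~Ding, F.~Huang and A.~Xia. A phase transition and critical phenomenon for the two-dimensional random field Ising model. arXiv:2310.12141.
\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{DW} J.~Ding and M.~Wirth. Correlation length of the two-dimensional random field Ising model via greedy lattice animal. \emph{Duke Math. J.} 172, 2023. Numbering refers to arXiv:2011.08768.
\bibitem{DX} J.~Ding and J.~Xia. Exponential decay of correlations in the two-dimensional random field Ising model. \emph{Invent. Math.} 224, 2021.
\bibitem{DZ} J.~Ding and Z.~Zhuang. Long range order for random field Ising and Potts models. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{IM} Y.~Imry and S.-K.~Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35, 1975.
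\bibitem{KST} L.~K\"ohler-Schindler and V.~Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.} 172, 2023. arXiv:2011.04618.
\bibitem{LS} T.~Leighton and P.~Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9, 1989.
\bibitem{OP} F.~Otto and M.~Palmieri. Quantitative homogenization of the maximal action of curves in a Brownian potential. arXiv:2604.27519.
\bibitem{OPW} F.~Otto, M.~Palmieri and C.~Wagner. On minimizing curves in a Brownian potential. arXiv:2503.12471.
\bibitem{Pf} C.-E.~Pfister. Large deviations and phase separation in the two-dimensional Ising model. \emph{Helv. Phys. Acta} 64, 1991.
\bibitem{Pis} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Math.} 1206, Springer, 1986.
\bibitem{RW} T.~Ried and C.~Wagner. Large scale regularity and correlation length for almost length-minimizing random curves in the plane. arXiv:2412.17625.
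\bibitem{ST} G.~Sapiro and A.~Tannenbaum. On affine plane curve evolution. \emph{J. Funct. Anal.} 119, 1994.
\bibitem{SS} Z.-Y.~Su and X.~Sun. The rounding length of the planar random-bond Potts model. arXiv:2612.07742.
\end{thebibliography}
\end{document}
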